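# Global uniqueness for point source backscattering: angularly analytic and generic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a potential in the three-dimensional wave equation from coincident source–receiver measurements on a sphere. We prove that every potential that is analytic in the angular variables is determined among all potentials, with no structural condition on the competitor. In particular, vanishing data force the potential to vanish. A generic smooth potential is also determined among all potentials. Finally, we weaken the angular control hypothesis of Rakesh and Uhlmann, and we improve Blåsten's logarithmic stability to Lipschitz stability.

## 1. Introduction

Let $B\subset\mathbb R^3$ be the open unit ball and $S$ its boundary. Let $\mathcal Q$ be the space of complex-valued $q\in H^7(\mathbb R^3)$ with compact support in $B$. For $a\in S$, the causal solution of $(\partial_t^2-\Delta-q)U^a=\delta(x-a)\delta(t)$ has the form
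$$U^a(x,t)=\frac{\delta(t-|x-a|)}{4\pi|x-a|}+u^a(x,t).$$
The *data* of $q$ are the values $u^a(a,t)$ for $a\in S$ and $0\le t\le2$. Equivalently, they are the function
$$\Phi(q)(a,\tau)=8\pi\,\partial_\tau\big(\tau u^a(a,2\tau)\big),\qquad (a,\tau)\in S\times(0,1).$$

Let $\Pi_\ell$ be the projection onto spherical harmonics of degree $\ell$, acting in the variable $x/|x|$ or $a$. Write $|\Omega p|^2=\sum_{i<j}|(x_i\partial_j-x_j\partial_i)p|^2$.

### Previous results

Rakesh and Uhlmann [1] proved that two smooth potentials with the same data coincide if their difference $p$ is *angularly controlled*:
$$\|\Omega p\|_{L^2(|x|=r)}\le M\|p\|_{L^2(|x|=r)}\qquad(0<r<1).\tag{1}$$
Rakesh [3] had treated two radial potentials and two ordered potentials. Uniqueness for two small potentials is noted in [1]. Blåsten [4] proved logarithmic stability in $L^2(B)$ under (1) and $C^7$ bounds. Recently Hu, Zhang, Zheng and Zou [5] showed that multifrequency point source backscattering data determine the support of $q$, if it is convex and $q$ has one sign near its boundary.

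All these results restrict both potentials or their difference. They do not decide whether zero data imply $q=0$. For plane waves, [2] calls this "the most basic question". The generic results for plane waves [6, 7, 8] are local or concern generic pairs, so they do not exclude an arbitrary second potential.

### New results

Call a function $v$ on $\mathbb R^3$ or on $S\times(0,1)$ **angularly analytic** if $\|\Pi_\ell v\|_{L^2}\le Ce^{-c\ell}$ for some $C,c>0$. No analyticity in $|x|$ or $\tau$ is required.

**Theorem A.** *A potential $q_1\in\mathcal Q$ is angularly analytic if and only if $\Phi(q_1)$ is. In that case, every $q_2\in\mathcal Q$ with the same data equals $q_1$.*

Thus zero, every radial potential, and every finite sum of spherical harmonics with radial coefficients is determined among all of $\mathcal Q$. Comparing $q$ with its rotations also shows that the data are independent of $a$ if and only if $q$ is radial.

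For $0<b<1$, a subscript $b$ on a function space means support in $\{|x|\le b\}$.

**Theorem B.** *The Fréchet space $C^\infty_b$, real or complex, contains a dense $G_\delta$ set of potentials each of which is determined by its data among all of $\mathcal Q$.*

**Theorem C.** *Fix $b<1$ and $M>0$. The estimate*
$$\|q_1-q_2\|_{L^2(B)}\le C\|\Phi(q_1)-\Phi(q_2)\|_{L^2(S\times(0,1))}$$
*holds for $q_1,q_2\in H^7_b$ in each of the following cases.*

*(a) $\|q_2\|_{H^7}\le M$ and $\|q_1-q_0\|_{C^1}<\epsilon$, where $q_0\in H^7_b$ is any angularly analytic potential. Here $\epsilon>0$ and $C$ depend on $q_0,b,M$.*

*(b) $\|q_1\|_{H^7},\|q_2\|_{H^7}\le M$ and $q_1-q_2$ satisfies (1). Here $C$ depends on $b,M$.*

**Theorem D.** *Suppose $q_1\ne q_2$ in $\mathcal Q$ have the same data. Put $p=q_1-q_2$ and $R=\max\{|x|:x\in\operatorname{supp}p\}$. Then*
$$\sqrt{R-r}\;\frac{\|\Omega p\|_{L^2(|x|>r)}}{\|p\|_{L^2(|x|>r)}}\longrightarrow\infty\qquad\text{as }r\uparrow R.\tag{2}$$

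Under (1) the quotient in (2) is bounded, so Theorem D contains the theorem of [1]. The constants in Theorem C come from compactness and are not explicit. We do not prove uniqueness for every pair of smooth potentials.

### Method

Theorem A has two steps. First, the derivative of $\Phi$ is semi-Fredholm and $\Phi$ commutes with rotations. The inverse function theorem then transfers angular analyticity from the data to *every* potential producing them. This is a form of the parameter trick used by Angenent [9]. Analytic Fredholm structure in backscattering goes back to [6, 7, 8].

Second, we strip layers using a decreasing radius of analyticity, as in the Ovsyannikov–Nirenberg method [10]. Inverting the spherical mean transform in degree $L$ across a layer of thickness $d$ costs about $e^{CL\sqrt d}$, which is too much for that method. Our main estimate, Proposition 5, shows that on multiple scattering terms the exponential cost is only $e^{CLd}$.

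## 2. Conventions

Put $Y^m=H^m((0,1);L^2(S))$ and $P_L=\sum_{\ell\le L}\Pi_\ell$. Write $v^g$ for the rotation of $v$ by $g\in SO(3)$. We use rotation-invariant norms. A hat denotes the Laplace transform in time.

We use the following standard fact. For $v$ in $H^m_b$ or $Y^m$, $m\ge0$, the map $g\mapsto v^g$ is real-analytic near the identity if and only if $\|\Pi_\ell v\|$ decays exponentially in that space.

To recall why, let $\Omega_e$ generate the rotations about $e\in S$. On the range of $\Pi_\ell$ its eigenvalues are $ik$, $|k|\le\ell$, so exponential decay gives a holomorphic extension in $g$. Conversely, analyticity gives $\|\Omega_e^kv\|\le C^{k+1}k!$. By Schur's lemma, the mean over $e$ of $\|\Omega_e^k\Pi_\ell v\|^2$ is at least $\ell^{2k}\|\Pi_\ell v\|^2/(2\ell+1)$. Now optimize in $k$.

If $v\in H^7_b$ is angularly analytic, interpolation shows that $\Pi_\ell v$ decays exponentially in $H^6$, hence in $C^1$. The same holds with $Y^7$ and $Y^6$.

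## 3. The linearization at zero

Let $\mathsf Mp(a,\tau)$ be the mean of $p$ over $|x-a|=\tau$, and set $Wp=\partial_\tau(\tau\mathsf Mp)$. This is the trace on $S$ of the free wave with Cauchy data $(p,0)$. Define
$$y_\ell(z)=\sum_{j=0}^\ell c_{\ell j}z^{-j},\qquad c_{\ell j}=\frac{(\ell+j)!}{2^jj!(\ell-j)!}\le\frac{(\ell+1)^{2j}}{j!},$$
$$K_\ell(z)=e^{-z}y_\ell(z),\qquad I_\ell(z)=\tfrac12\big(K_\ell(-z)-(-1)^\ell K_\ell(z)\big).$$

The following facts are classical [11, §§10.47–10.60]. Both $K_\ell$ and $I_\ell$ solve $u''=(1+\ell(\ell+1)z^{-2})u$, and $I_\ell(iz)=i^{\ell+1}zj_\ell(z)$. For $G(x,y)=e^{-\kappa|x-y|}/(4\pi|x-y|)$ and a spherical harmonic $Y$ of degree $\ell$,
$$\int_SG(r\omega,r'\omega')Y(\omega')\,d\omega'=\frac{I_\ell(\kappa\min(r,r'))\,K_\ell(\kappa\max(r,r'))}{\kappa rr'}\,Y(\omega).\tag{3}$$
Also,
$$y_\ell(z)y_\ell(-z)=\sum_{j=0}^\ell(-1)^j\binom{2j}{j}4^{-j}\frac{(\ell+j)!}{(\ell-j)!}z^{-2j}.$$
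This identity gives
$$|y_\ell(z)y_\ell(-z)-1|\le\tfrac13\qquad(|z|\ge2\ell+2),\tag{4}$$
and $|y_\ell|\ge1$ on the imaginary axis. There is no zero of $y_\ell$ with $\operatorname{Re}z>0$. Otherwise $K_\ell(zr)$ would be a Dirichlet eigenfunction of $-\partial_r^2+\ell(\ell+1)r^{-2}$ on $(1,\infty)$ with eigenvalue $-z^2\notin[0,\infty)$. The maximum principle for $1/y_\ell$ therefore gives
$$|y_\ell(z)|\ge1\qquad(\operatorname{Re}z\ge0).\tag{5}$$

For $0<r<1$, let $\Gamma_{\ell,r}$ be the function on $[0,\infty)$ with Laplace transform $y_\ell(sr)/y_\ell(s)-1$. For $v$ supported in $[0,\infty)$, set
$$\mathcal J_\ell v(r)=2\,(v+\Gamma_{\ell,r}*v)(1-r).$$
This uses only $v|_{(0,1-r]}$, and $\mathcal J_\ell:L^2(0,1)\to L^2(r_0,1)$ is bounded for $r_0>0$. If $c>0$ and $e^{-c\tau}v\in L^2$, then in the $L^2$ sense
$$\mathcal J_\ell v(r)=\frac1{\pi i}\int_{\operatorname{Re}s=c}\frac{K_\ell(sr)}{K_\ell(s)}\,\hat v(s)\,ds.\tag{6}$$

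The next lemma uses division by Hankel functions, as in [12, 13].

**Lemma 1.** *For $p\in L^2_b$ we have $\frac12\|p\|_{L^2}\le\|Wp\|_{Y^0}\le C_b\|p\|_{L^2}$, and*
$$r\,\Pi_\ell p(r\,\cdot)=(\mathcal J_\ell\Pi_\ell Wp)(r)\quad\text{for a.e. }r.\tag{7}$$

*Proof.* By density and orthogonality, take $p=r^{-1}f(r)Y(\omega)$ with $f\in C_c^\infty(0,b)$ real and $Y$ normalized of degree $\ell$. Then $Wp=w(\tau)Y(a)$, and (3) gives
$$\hat w=K_\ell F,\qquad F(s)=\int I_\ell(s\rho)f(\rho)\,d\rho.$$
The function $F$ is entire, has parity $(-1)^{\ell+1}$, is $O(s^{\ell+1})$ at $0$, and decays rapidly in vertical strips. Plancherel's theorem for the Hankel transform gives $\int_{\mathbb R}|F(i\eta)|^2d\eta=\pi\|f\|^2$.

On the imaginary axis, $\overline FF'$ is imaginary and the Wronskian gives $\operatorname{Re}(\overline{K_\ell}K_\ell')=-1$. Hence
$$\int_0^\infty\tau|w|^2d\tau=-\frac1{2\pi}\operatorname{Re}\int\overline{\hat w}\,\hat w'\,d\eta=\tfrac12\|f\|^2,$$
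which is the trace identity of [14]. Since $w=0$ for $\tau<1-b$, the upper bound follows.

Let $\check F$ be the inverse Fourier transform of $F(i\eta)$. By parity, $\|\check F\|^2_{L^2(-\infty,0)}=\frac14\|f\|^2$. We have $e^{-s}F=\hat w/y_\ell$, so by (5) the function $\check F(\tau-1)$ is the image of $w$ under a causal $L^2$ contraction. Thus $\frac14\|f\|^2\le\|w\|^2_{L^2(0,1)}$.

Finally, the integrand $K_\ell(sr)F(s)$ in (6) is entire. Move the contour to the imaginary axis and symmetrize under $s\mapsto-s$. The result is $\pi^{-1}\int_{\mathbb R}I_\ell(-i\eta r)F(i\eta)\,d\eta$, which equals $f(r)$ by Hankel inversion. ∎

## 4. The Born series

Let $\mathcal E=(2\pi)^{-1}\delta(t^2-|x|^2)1_{t>0}$ be the free fundamental solution. For $f_j\in C^1_b$, set $U_0=\mathcal E(x-a,t)$ and
$$U_n[f_1,\dots,f_n]=\mathcal E*\big(f_nU_{n-1}[f_1,\dots,f_{n-1}]\big).$$
Write $D=|x-a|$. For $n\ge1$, $U_n$ vanishes when $t<D$, and for $t>D$ we have
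$$U_n=c_n(t^2-D^2)^{n-1}\int\prod_{j=1}^nf_j\Big(a+s_j(x-a)+tz_j^\parallel+\sqrt{t^2-D^2}\,z_j^\perp\Big)\,d\mathbb P_n.\tag{8}$$
Here $c_n=(2\pi4^nn!(n-1)!)^{-1}$, and $\parallel,\perp$ refer to the direction $x-a$. The fixed probability measure $\mathbb P_n$ is carried by tuples $(s_j,z_j)_{j\le n}$ with $0\le s_j\le1$ and $|z_j|\le\frac12$.

To see (8), note that $U_n$ integrates $\prod f_j$, evaluated at the intermediate vertices, over paths of $n+1$ future null segments from $(a,0)$ to $(x,t)$. The measure on paths is positive, Lorentz invariant and homogeneous under dilations. Its mass is $\mathcal E^{*(n+1)}=c_n(t^2-D^2)^{n-1}$, by Riesz's formula [15]. Let $\mathbb P_n$ be the normalized law of the vertices $(z_j,s_j)$ for total displacement $(0,1)$. The boost and dilation taking $(0,1)$ to $(x-a,t)$ give (8).

The series $\sum_{n\ge1}U_n[q,\dots,q]$ converges locally uniformly to $u^a$. Therefore $\Phi(q)=\sum_{n\ge1}\Phi_n[q,\dots,q]$, where
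$$\Phi_n=8\pi\partial_\tau\big(\tau T_n(a,2\tau)\big),\qquad T_n[f_1,\dots,f_n](a,t)=c_nt^{2n-2}\int\prod_jf_j(a+tz_j)\,d\mathbb P_n.\tag{9}$$
We have $\Phi_1=W$. The values of $\Phi_n$ up to time $\tau$ depend only on the $f_j$ in $|x|\ge1-\tau$.

Let $n\ge2$. Single out one slot $i$, write $f_i=p$, and put $\mathcal F=\prod_{j\ne i}\|f_j\|_{C^1}$. Cutting each path at its $i$-th vertex gives
$$T_n(a,t)=\int p(x)k(x,a,t)\,dx,\qquad k=U_{i-1}[f_1,\dots,f_{i-1}]*_tU_{n-i}[f_n,\dots,f_{i+1}].\tag{10}$$
Thus $\Phi_n=\int_0^bE_\rho(p(\rho\,\cdot))\rho^2d\rho$, where
$$E_\rho h(a,\tau)=8\pi\partial_\tau\Big(\tau\int_Sk(\rho\omega,a,2\tau)h(\omega)\,d\omega\Big).$$

**Lemma 2.** *For all $\varepsilon,r_0>0$ there are $C,\gamma$, independent of $n\ge2$, $i$ and the $f_j$, such that:*

*(a) The map $p\mapsto\Phi_n$ is compact from $L^2_b$ to $Y^0$, with norm at most $C\varepsilon^n\mathcal F$.*

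*(b) For $r_0\le\rho\le b$, $E_\rho h$ vanishes when $\tau<1-\rho$, and*
$$\|E_\rho h(\cdot,\tau)\|_{L^2(S)}\le C\varepsilon^n\mathcal Fe^{\gamma\tau}\|h\|_{L^2(S)}.$$

*Proof.* Differentiating (8) gives
$$|U_n|+\sqrt{t-D}\,|\partial_tU_n|\le Cn^2\frac{(1+t)^{2n}}{(2n)!}\prod_j\|f_j\|_{C^1}.$$
For any $\gamma>0$ we have $(1+t)^{2n}/(2n)!\le\gamma^{-2n}e^{\gamma(1+t)}$. In (10), $1-b\le D\le2$, and at most one factor is $U_0$. So $k$ is supported in $t\ge2D$, is continuous there, and satisfies
$$|k|+\sqrt{t-2D}\,|\partial_tk|\le C\varepsilon^n\mathcal Fe^{\gamma t}$$
for suitable $C,\gamma$. After enlarging these constants,
$$\Phi_n(a,\tau)=\int_{D=\tau}k_0(x,a)p(x)\,dS_x+\int_{D<\tau}k_1(x,a,\tau)p(x)\,dx,$$
where $k_0$ is continuous, $|k_0|\le C\varepsilon^n\mathcal F$, and $|k_1|\le C\varepsilon^n\mathcal Fe^{\gamma\tau}(\tau-D)^{-1/2}$.

Cauchy–Schwarz on the spheres $D=\text{const}$ and Young's inequality give the bound in (a). The second operator is the norm limit of the Hilbert–Schmidt operators obtained by deleting $\tau-D<\theta$, as $\theta\to0$. For the first, approximate $k_0$ uniformly by polynomials in $(x,a)$. This reduces compactness to that of $p\mapsto\tau\mathsf Mp$. That map is compact because it is the trace on $S\times(0,1)$ of a wave bounded in $H^1(\mathbb R^3\times(0,1))$ by $C\|p\|_{L^2}$.

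For (b), let $D=|\rho\omega-a|\ge1-\rho$. In polar coordinates about $a$ we have $d\omega=\rho^{-1}D\,dD\,d\varphi$, and likewise with $a$ and $\omega$ exchanged. Schur's test gives the claim. ∎

Define
$$A(q_1,q_2)p=\sum_{n\ge1}\sum_{i=1}^n\Phi_n[\underbrace{q_1,\dots,q_1}_{i-1},p,q_2,\dots,q_2].$$
By Lemmas 1 and 2, $A:C^1_b\times C^1_b\to\mathcal L(L^2_b,Y^0)$ is holomorphic, and $A(q_1,q_2)-W$ is compact. Telescoping gives
$$\Phi(q_1)-\Phi(q_2)=A(q_1,q_2)(q_1-q_2),\tag{11}$$
which is a form of the identity used in [1]. All these maps commute with rotations.

**Lemma 3.** *For $m=6,7$, the map $\Phi:H^m_b\to Y^m$ is holomorphic, and $\Phi'(q)-W$ is compact. The operator $W:H^6_b\to Y^6$ is bounded below.*

*Proof.* For smooth $f_j$, (9) gives
$$\tau\partial_\tau\Phi_n[f_1,\dots,f_n]=(2n-2)\Phi_n[f_1,\dots,f_n]+\sum_j\Phi_n[\dots,(x-a)\cdot\nabla f_j,\dots].$$
So for $l\le m$, $(\tau\partial_\tau)^l\Phi_n$ is a sum of at most $(Cn)^m$ terms $\pm a^\alpha\Phi_n[V_1f_1,\dots,V_nf_n]$. The $V_j$ are products of $x\cdot\nabla$ and coordinate derivatives, of total order at most $m$.

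Put a factor carrying the most derivatives in $L^2$. Each other factor carries at most $\lfloor m/2\rfloor$ derivatives, so it is bounded in $H^3\subset C^1$. Since $\Phi_n=0$ for $\tau<1-b$, Lemmas 1 and 2 give, for every $\varepsilon>0$,
$$\|\Phi_n[f_1,\dots,f_n]\|_{Y^m}\le C_\varepsilon\varepsilon^n\prod_j\|f_j\|_{H^m}.$$
This extends by density and proves holomorphy. For smooth $q$, the same expansion and Lemma 2(a) show that each term of $\Phi'(q)-W$ is compact. Norm limits give compactness for all $q$. The last assertion follows from Lemma 1 and $\partial_\tau^6Wp=W\Delta^3p$. ∎

## 5. Angular regularity

**Proposition 4.** *Let $q\in H^7_b$.*

*(a) $q$ is angularly analytic if and only if $\Phi(q)$ is.*

*(b) In that case, every $p\in L^2_b$ with $A(q,q)p=0$ is angularly analytic.*

*Proof.* Suppose $\mathcal K$ is compact, either from $H^6_b$ to $Y^6$ or from $L^2_b$ to $Y^0$. The orthogonal projections $P_L$ increase to the identity, so $\|\mathcal K(1-P_L)\|\to0$. We have
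$$c\|p\|\le\|Wp\|\le\|(W+\mathcal K)p\|+\|\mathcal K\|\|P_Lp\|+\|\mathcal K(1-P_L)\|\|p\|.$$
For large $L$, the map $p\mapsto((W+\mathcal K)p,P_Lp)$ is therefore bounded below. It has a bounded left inverse $J$, since the spaces are Hilbert spaces.

(a) Suppose $\Phi(q)$ is angularly analytic. It lies in $Y^7$, so $g\mapsto\Phi(q)^g$ is analytic in $Y^6$. Take $W+\mathcal K=\Phi'(q)$ and define $\Psi(f)=J(\Phi(f),P_Lf)$ on $H^6_b$. This map is holomorphic and $\Psi'(q)$ is the identity, so it has a local holomorphic inverse. The orbit $g\mapsto q^g$ is continuous in $H^6_b$. Hence for $g$ near the identity,
$$q^g=\Psi^{-1}\Big(J\big(\Phi(q)^g,(P_Lq)^g\big)\Big).$$
The right side is analytic in $g$, so $q$ is angularly analytic. The converse follows from $\Phi(q)^g=\Phi(q^g)$.

(b) Take $W+\mathcal K=A(q,q)$ on $L^2_b$. The operator $R_gf=J(A(q^g,q^g)f,P_Lf)$ is analytic in $g$ and is the identity at $g=1$. So $p^g=R_g^{-1}J(0,(P_Lp)^g)$ is analytic near $g=1$. ∎

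## 6. The main estimate

Fix $0<r_0<b<1$ and $\delta>0$. Consider a term (10) with $n\ge2$. Assume that each $f_j$, $j\ne i$, is supported in $\Sigma=\{r_0\le|x|\le b\}$ and has a single angular degree: $f_j=\Pi_{\ell_j}f_j$. Let $L\ge0$, $\rho\in[r_0,b]$ and $h\in L^2(S)$, and put
$$N=\sum_{j\ne i}\ell_j,\qquad\Lambda=1+L+N.$$
In this section unmarked norms are $L^2(S)$ norms or operator norms on $L^2(S)$.

**Proposition 5.** *For each $\varepsilon>0$ there is $C=C(r_0,b,\delta,\varepsilon)$ such that for all $\lambda\ge C$,*
$$\int_{r_0}^\rho e^{-\lambda\Lambda(\rho-r)}\big\|(\mathcal J_L\Pi_LE_\rho h)(r)\big\|\,dr\le\frac C{\sqrt\lambda}\,\varepsilon^ne^{\delta N}\mathcal F\|h\|.$$

We first prove an estimate at fixed frequency. Let $\kappa=\sigma+i\eta$ with $\sigma>0$. Let $Z_1(\omega,a)$ and $Z_2(\omega,a)$ be the Laplace transforms at $\kappa$ of the two factors of $k$ in (10), evaluated at $x=\rho\omega$. After relabelling, each has the form
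$$Z(\omega,a)=\int_{\Sigma^m}G(\rho\omega,x_m)f_m(x_m)G(x_m,x_{m-1})\cdots f_1(x_1)G(x_1,a)\,dx,\tag{12}$$
with $m=i-1$ or $m=n-i$. For $m=0$ this means $G(\rho\omega,a)$. Set
$$X(\kappa)=\Pi_L\int_SZ_1(\omega,\cdot)Z_2(\omega,\cdot)h(\omega)\,d\omega,$$
$$\alpha(\nu,r)=\operatorname{Re}\sqrt{\kappa^2+\nu^2/r^2},\qquad\phi(\nu,r)=\int_r^1\alpha(\nu,t)\,dt.$$
The square root is the one with positive real part.

**Lemma 6.** *There are $C_1,C_2$, depending only on $r_0,b,\delta$, such that if $\sigma\ge C_1\Lambda$ and $|\kappa|\le2\sigma^2$, then*
$$\|X(\kappa)\|\le C_2^n\sigma^{2-n}\,\frac{\sigma^2+|\kappa|^2/\sigma}{|\kappa|^3}\,e^{\delta N}e^{-2\phi(L/2,\rho)}\mathcal F\|h\|.$$

*Proof.* We choose $\mu>0$ small in terms of $r_0,\delta$, and then $C_1\ge1/\mu$ large.

*Step 1: the damping rate is convex in the degree.* Let $0\le\nu\le2\mu|\kappa|$ and $r\ge r_0$. Then
$$\alpha=\sum_{j\ge0}\binom{1/2}{j}(\nu/r)^{2j}\operatorname{Re}\kappa^{1-2j}.$$
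The inequality $|\cos(2j-1)\theta|\le(2j-1)|\cos\theta|$ gives $|\operatorname{Re}\kappa^{1-2j}|\le(2j-1)\sigma|\kappa|^{-2j}$ for $j\ge1$. For small $\mu$ the term $j=1$ therefore dominates $\partial_\nu^2\alpha$. Integrating from $\nu=0$, we obtain
$$\frac\sigma{2r^2|\kappa|^2}\le\partial_\nu^2\alpha\le\frac{2\sigma}{r^2|\kappa|^2},\qquad0\le\partial_\nu\alpha\le\frac\delta4,\qquad0\le\alpha-\sigma\le\frac{\sigma\nu^2}{r^2|\kappa|^2}\le\sigma.\tag{13}$$

*Step 2: the free propagator.* Let $\ell+1\le2\mu|\kappa|$ and $z=\kappa r$ with $r\ge r_0$. By (4), $y_\ell(z)=\prod_{j=1}^\ell(1-z_j/z)$ with $|z_j|\le2\ell+2$. Hence $\psi=y_\ell'/y_\ell=\sum_jz_j/(z(z-z_j))$ satisfies
$$|\psi|\le C\ell(\ell+1)|z|^{-2},\qquad|\psi'|\le C\ell(\ell+1)|z|^{-3}.$$
The differential equation reads $(1-\psi)^2+\psi'=1+\ell(\ell+1)z^{-2}$. Since $\psi$ is small,
$$1-\psi=\sqrt{1+\ell^2/z^2}+O(\ell|z|^{-2}).$$
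Integrating along the ray from infinity gives
$$\log|K_\ell(\kappa r)|=-\sigma r+\int_r^\infty(\alpha(\ell,t)-\sigma)\,dt+O(1).\tag{14}$$
This holds uniformly whenever $\sigma>0$ and $\ell+1\le2\mu|\kappa|$.

By (13), the integral in (14) is at most $4\mu^2\sigma/r\le\sigma r$. Thus $|K_\ell(\kappa r)|\le C$, and then (4) gives $|I_\ell(\kappa r)K_\ell(\kappa r)|\le C$. Using (14) again, the multiplier in (3) has modulus at most
$$C|\kappa|^{-1}e^{-|\phi(\ell,r)-\phi(\ell,r')|}\qquad(r_0\le r,r'\le1).\tag{15}$$

*Step 3: low source degrees.* Let $Z^{(\ell)}$ be the degree $\ell$ component of (12) in the variable $a$, where $\ell\le\mu|\kappa|$. Regard it as the kernel of an operator from $L^2(S_a)$ to $L^2(S_\omega)$.

Multiplication by $f_j$ changes degrees by at most $\ell_j$. So all intermediate and final degrees lie in $[\ell_-,\ell+N]$, where $\ell_-=\max(\ell-N,0)$. As $\alpha$ increases with the degree, each propagator obeys (15) with $\ell_-$ in place of $\ell$. Integrate (12) in the radial variables, use the triangle inequality in the exponent, and note that $\phi(\ell_-,\rho)\ge\phi(\ell,\rho)-\delta N/4$. This gives
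$$\|Z^{(\ell)}\|\le Qe^{-\phi(\ell,\rho)},\qquad Q=(C/|\kappa|)^{m+1}e^{\delta N/4}\prod_{j\le m}\|f_j\|_\infty.\tag{16}$$

For a kernel $V$, define
$$\|V\|_*=\max\Big(\sup_\omega\|V(\omega,\cdot)\|,\ \sup_a\|V(\cdot,a)\|\Big).$$
By Cauchy–Schwarz and Schur's test, the pointwise product $V_1V_2$ is the kernel of an operator of norm at most $\|V_1\|_*\|V_2\|_*$.

For $\zeta\in\mathbb C$, put $Z^\zeta=\sum_{\ell\le\mu|\kappa|}\zeta^\ell Z^{(\ell)}$. We claim that
$$\|Z^\zeta\|_*^2\le(2N+1)^2\sum_{\ell\le\mu|\kappa|}(2\ell+1)|\zeta|^{2\ell}\|Z^{(\ell)}\|^2.\tag{17}$$
In a rotation-invariant subspace of $L^2(S)$ of dimension $d$, the addition theorem gives $\|u\|_\infty^2\le d\|u\|^2$. For fixed $\omega$, the functions $Z^{(\ell)}(\omega,\cdot)$ are orthogonal, and the range of $Z^{(\ell)}$ lies in an invariant subspace of dimension at most $(2N+1)^2(2\ell+1)$. For fixed $a$, we have $\|Z^{(\ell)}(\cdot,a)\|^2\le(2\ell+1)\|Z^{(\ell)}\|^2$, and each degree in $\omega$ occurs for at most $2N+1$ values of $\ell$. These two observations prove (17).

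Let $\beta=\partial_\nu\phi(L/2,\rho)\ge0$ and $w=|\kappa|/\sqrt\sigma\ge1$. By (13) and $1-\rho\ge1-b$,
$$\phi(\ell,\rho)\ge\phi(L/2,\rho)+\beta(\ell-L/2)+c(\ell-L/2)^2/w^2.$$
Also,
$$\sum_{\ell\ge0}(2\ell+1)e^{-2c(\ell-L/2)^2/w^2}\le Cw(w+L)\le C(w^2+\sigma^2).$$
For $|\zeta|=e^\beta$, (16) and (17) now yield
$$\|Z^\zeta\|_*\le C(2N+1)Q\,(w^2+\sigma^2)^{1/2}e^{\beta L/2-\phi(L/2,\rho)}.$$

Consider the $L^2(S)$-valued polynomial
$$\mathcal P(\zeta)=\Pi_L\int_SZ_1^\zeta(\omega,\cdot)Z_2^\zeta(\omega,\cdot)h(\omega)\,d\omega.$$
A product of harmonics of degrees $\ell,\ell'$ has no component of degree $L$ if $\ell+\ell'<L$. So $\mathcal P$ is divisible by $\zeta^L$. The maximum principle for $\zeta^{-L}\mathcal P$ on $|\zeta|\le e^\beta$ gives
$$\|\mathcal P(1)\|\le C^n|\kappa|^{-n-1}(2N+1)^2e^{\delta N/2}(w^2+\sigma^2)e^{-2\phi(L/2,\rho)}\mathcal F\|h\|.$$
This is within the asserted bound.

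*Step 4: high source degrees.* Let $G^>(x,a)$ be the part of $G(x,a)$ of degree greater than $\mu|\kappa|$ in $a$. We claim that
$$|G^>(x,a)|\le Ce^{-\sigma(1-|x|)-c\sigma}\qquad(x\in\Sigma),\tag{18}$$
with $c>0$ independent of $C_1$.

Let $r=|x|$ and let $\theta$ be the angle between $x$ and $a$. The function $D(\theta)=(1+r^2-2r\cos\theta)^{1/2}$ is holomorphic and bounded away from zero in a strip independent of $r\in[r_0,b]$. For real $|\theta|\le\pi$ we have $D\ge1-r+c\theta^2$ and $|D'|\le C|\theta|$. For small $\vartheta>0$, Taylor's formula gives
$$\operatorname{Re}\big(\kappa D(\theta\pm i\vartheta)\big)\ge\sigma(1-r)+c\sigma\theta^2-C|\kappa|(\vartheta|\theta|+\vartheta^2)\ge\sigma(1-r)-C|\kappa|^2\vartheta^2/\sigma.$$
Take $\vartheta=\mu_1\sigma/|\kappa|$ with $\mu_1$ small. Shifting contours, the cosine coefficients in $G=\sum_jG_j\cos j\theta$ satisfy
$$|G_j|\le Ce^{-\sigma(1-r)+C\mu_1^2\sigma-\vartheta j}.$$
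The function $\cos j\theta$ is a polynomial of degree $j$ in $a$, bounded by $1$ on $S$. Its part of degree greater than $\mu|\kappa|$ vanishes if $j\le\mu|\kappa|$, and is bounded by $C(j+1)$ in any case. Therefore
$$|G^>|\le C\vartheta^{-2}e^{-\sigma(1-r)+C\mu_1^2\sigma-\mu\mu_1\sigma/2}.$$
Since $\vartheta^{-1}\le2\sigma/\mu_1$, choosing $\mu_1$ small relative to $\mu$ proves (18).

For $x\in\Sigma$ we also have $|G(x,a)|\le Ce^{-\sigma(1-|x|)}$. Formula (3), with $\ell=0$ and $\sigma$ in place of $\kappa$, gives
$$\int_\Sigma|G(x,y)|e^{-\sigma(1-|y|)}dy\le\frac C\sigma e^{-\sigma(1-|x|)}.$$
Inserting these bounds in (12) shows that $|Z|\le C(C/\sigma)^me^{-\sigma(1-\rho)}\prod\|f_j\|_\infty$. By (18), the high-degree part of $Z$ obeys the same bound with an extra factor $e^{-c\sigma}$. Hence
$$\|X(\kappa)-\mathcal P(1)\|\le C^n\sigma^{1-n}e^{-c\sigma}e^{-2\sigma(1-\rho)}\mathcal F\|h\|.$$
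By (13), $2\phi(L/2,\rho)\le2\sigma(1-\rho)+\sigma/(r_0C_1)^2$. Choose $C_1$ so large that $(r_0C_1)^{-2}\le c/2$. Finally, $|\kappa|\le2\sigma^2$ implies $e^{-c\sigma/2}\le C|\kappa|^{-3}$. This proves the lemma. ∎

*Proof of Proposition 5.* Let $v=\Pi_LE_\rho h$. Use (6) with $s=2\kappa$ and $\sigma=C_0\Lambda$, where $C_0$ is large in terms of $C_1$, $C_2/\varepsilon$ and the constant $\gamma$ of Lemma 2. Write $\mathcal J_Lv=V_1+V_2$, splitting the integral into $|\eta|\le\sigma^2$ and $|\eta|>\sigma^2$. Take $\lambda\ge8C_0$, so that $\lambda\Lambda-4\sigma\ge\lambda\Lambda/2$.

The definition of $E_\rho$ gives $\hat v(2\kappa)=-4\pi\kappa X'(\kappa)$. For $|\eta|\le\sigma^2$, Lemma 6 applies on the unit disc about $\kappa$, and $\phi(L/2,\rho)$ varies by $O(1)$ on that disc. Cauchy's estimate gives
$$\|\hat v(2\kappa)\|\le C\varepsilon^ne^{\delta N}\Big(\frac{\sigma^2}{|\kappa|^2}+\frac1\sigma\Big)e^{-2\phi(L/2,\rho)}\mathcal F\|h\|.$$
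The integral of the bracket over $|\eta|\le\sigma^2$ is at most $(\pi+2)\sigma$. Applying (14) at $2\kappa$ gives
$$|K_L(2\kappa r)/K_L(2\kappa)|\le Ce^{2\phi(L/2,r)}.$$
Since $\alpha\le2\sigma$, for $r_0\le r\le\rho$ we obtain
$$\|V_1(r)\|\le C\varepsilon^ne^{\delta N}\sigma e^{4\sigma(\rho-r)}\mathcal F\|h\|.$$
Its weighted integral is at most $C\lambda^{-1}\varepsilon^ne^{\delta N}\mathcal F\|h\|$.

For $|\eta|>\sigma^2$ we have $|s|\ge(L+1)^2$. Write
$$\frac{K_L(sr)}{K_L(s)}=e^{s(1-r)}\sum_jr^{-j}\,\frac{c_{Lj}s^{-j}}{y_L(s)}.$$
By (5), the last fraction has modulus at most $1/j!$. Apply Plancherel's theorem to each term, and then Lemma 2(b):
$$\|e^{-2\sigma(1-r)}V_2\|_{L^2((r_0,1)\times S)}\le C\|e^{-2\sigma\tau}v\|_{L^2((0,\infty)\times S)}\le C\varepsilon^ne^{-2\sigma(1-\rho)}\mathcal F\|h\|.$$
By Cauchy–Schwarz, the weighted integral of $\|V_2\|$ is at most $C(\lambda\Lambda)^{-1/2}\varepsilon^n\mathcal F\|h\|$. ∎

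## 7. The kernel of $A(q_1,q_2)$

**Proposition 7.** *If $q_1,q_2\in H^7_b$ and $p\in L^2_b$ are angularly analytic and $A(q_1,q_2)p=0$, then $p=0$.*

*Proof.* Suppose $p\ne0$. Let $R>0$ be the outer radius of its support, and put $r_0=R/4$. Multiply $q_1,q_2,p$ by a smooth radial cutoff that vanishes on $|x|\le R/4$ and equals $1$ on $|x|\ge R/2$. By (9), the equation still holds for $\tau<1-R/2$. Choose $\delta>0$ such that
$$\Theta:=1+\sum_{j=1,2}\sum_\ell e^{3\delta\ell}\|\Pi_\ell q_j\|_{C^1}<\infty,\qquad\sum_\ell e^{\delta\ell}\|\Pi_\ell p\|_{L^2}<\infty.$$

Write $p_L(r)=\Pi_Lp(r\,\cdot)$. Expand all the factors in $A(q_1,q_2)p=0$ into angular degrees. The expansion converges absolutely in $Y^0$ by Lemmas 1 and 2. Applying (7) gives, for a.e. $r\in(R/2,R)$,
$$r\,p_L(r)=-\sum_{n\ge2}\sum_{i=1}^n\sum_{(\ell_j)_{j\ne i}}\sum_{L'}\int_r^R\big(\mathcal J_L\Pi_LE_\rho\,p_{L'}(\rho)\big)(r)\,\rho^2d\rho.\tag{19}$$
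Here $E_\rho$ is formed from $f_j=\Pi_{\ell_j}q_1$ for $j<i$ and $f_j=\Pi_{\ell_j}q_2$ for $j>i$.

Only terms with $L\le L'+N$ occur. Indeed, $E_\rho h$ is multilinear and rotation-equivariant in the $f_j$ and $h$. A tensor product of representations of degrees $\ell_j$ and $L'$ contains no degree above $L'+N$.

For large $\lambda$, put $d=\delta/(2\lambda)<R/2$ and define
$$w_L(r)=e^{(L+1)(\delta-\lambda(R-r))},\qquad\mathcal N=\sum_L\int_{R-d}^Rw_L(r)\|p_L(r)\|_{L^2(S)}\,dr<\infty.$$
For $R-d\le r\le\rho\le R$ we have
$$w_L(r)\le e^{\delta N/2}w_L(\rho)e^{-\lambda\Lambda(\rho-r)},\qquad\sum_{L\le L'+N}w_L(\rho)\le C_\delta e^{\delta N}w_{L'}(\rho).$$
Take norms in (19), multiply by $w_L(r)$, integrate in $r$, and sum in $L$. Proposition 5 with $\varepsilon=1/(2\Theta)$ gives
$$\mathcal N\le\frac C{\sqrt\lambda}\sum_{n\ge2}n\varepsilon^n\Theta^{n-1}\,\mathcal N\le\frac{C'}{\sqrt\lambda}\,\mathcal N,$$
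with $C'$ independent of $\lambda$. For large $\lambda$ this forces $\mathcal N=0$, which contradicts the definition of $R$. ∎

**Proposition 8.** *If $q_1,q_2\in C^1_b$, $0\ne p\in L^2_b$ and $A(q_1,q_2)p=0$, then (2) holds, with the value $+\infty$ allowed for its numerator.*

*Proof.* Let $d=R-r<R/2$, and write $\|\cdot\|_r$ for the norm of $L^2(|x|>r)$. The function $Wp=(W-A(q_1,q_2))p$ vanishes for $\tau<1-R$. For $1-R<\tau<1-r$, Lemma 2(b) gives
$$\|Wp(\cdot,\tau)\|_{L^2(S)}\le C\int_r^R\|p(\rho\,\cdot)\|_{L^2(S)}\,d\rho\le C\sqrt d\,\|p\|_r.$$
Hence $\|Wp\|_{L^2(S\times(0,1-r))}\le Cd\|p\|_r$.

Fix $T\ge1$, and let $\ell+1\le Td^{-1/2}$ and $r'\in[r,R]$. On the line $\operatorname{Re}s=1/d$, (5) and the bound on $c_{\ell j}$ give
$$|\hat\Gamma_{\ell,r'}(s)|\le\exp\Big(\frac{(\ell+1)^2}{r'|s|}\Big)-1\le\frac{C_T}{d|s|}.$$
By Plancherel's theorem, $\|\Gamma_{\ell,r'}\|_{L^2(0,d)}\le C_Td^{-1/2}$. So (7) and Cauchy–Schwarz give
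$$\|\Pi_\ell p\|_r\le C_T\|\Pi_\ell Wp\|_{L^2(S\times(0,1-r))}.$$
Together, these degrees contribute at most $C_Td^2\|p\|_r^2$ to $\|p\|_r^2$. For small $d$ it follows that
$$\|\Omega p\|_r^2=\sum_\ell\ell(\ell+1)\|\Pi_\ell p\|_r^2\ge\tfrac12(Td^{-1/2}-1)^2\|p\|_r^2.$$
The lower limit in (2) is thus at least $T/\sqrt2$, and $T$ is arbitrary. ∎

## 8. Proofs of the theorems

**Theorem A.** Choose $b<1$ with $q_1,q_2\in H^7_b$. The equivalence is Proposition 4(a). If the common data are angularly analytic, that proposition shows that both $q_1$ and $q_2$ are angularly analytic. Then (11) and Proposition 7 give $q_1=q_2$. ∎

**Theorem D.** Combine (11) with Proposition 8. ∎

**Theorem C(a).** By Propositions 4(b) and 7, $A(q_0,q_0)$ is injective on $L^2_b$. It is a compact perturbation of $W$, which is bounded below. Hence $A(q_0,q_0)$ is bounded below.

If the assertion fails, there are $q_{1k}\to q_0$ in $C^1$ and $q_{2k}$ with $\|q_{2k}\|_{H^7}\le M$ such that
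$$\|\Phi(q_{1k})-\Phi(q_{2k})\|_{Y^0}<k^{-1}\|q_{1k}-q_{2k}\|_{L^2}.\tag{20}$$
Along a subsequence, $q_{2k}$ converges in $C^1$ to some $q_*\in H^7_b$. By continuity, $\Phi(q_*)=\Phi(q_0)$, so $q_*=q_0$ by Theorem A. Therefore $A(q_{1k},q_{2k})\to A(q_0,q_0)$ in operator norm. These operators are uniformly bounded below for large $k$, which contradicts (11) and (20). ∎

**Theorem C(b).** Suppose (20) holds for a sequence of admissible pairs. Pass to a subsequence with $q_{jk}\to q_j$ in $C^1$, and let $p_k$ be $q_{1k}-q_{2k}$ normalized in $L^2$. Then $A(q_1,q_2)p_k\to0$. Since $W$ is bounded below and $A(q_1,q_2)-W$ is compact, a subsequence of $p_k$ converges in $L^2$ to a unit vector $p$ with $A(q_1,q_2)p=0$. By (1) and Fatou's lemma for the sum over degrees, $\|\Omega p\|_r\le M\|p\|_r$ for all $r$. This contradicts Proposition 8. ∎

**Theorem B.** Angularly analytic potentials are dense in $C^\infty_b$, because $P_Lq\to q$ in every Sobolev norm. For each integer $M$ with $1-1/M>b$, apply Theorem C(a) with support radius $1-1/M$ and bound $M$. Let $\mathcal U_M\subset C^\infty_b$ be the union of the resulting $C^1$ neighborhoods of all angularly analytic $q_0\in C^\infty_b$.

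Each $\mathcal U_M$ is open and dense, so $\bigcap_M\mathcal U_M$ is a dense $G_\delta$ by Baire's theorem. Let $q_1$ belong to this set, and let $q_2\in\mathcal Q$ have the same data. For some $M$ we have $q_2\in H^7_{1-1/M}$ and $\|q_2\|_{H^7}\le M$. Theorem C(a) then gives $q_1=q_2$. ∎
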